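\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\snorm}[1]{\lVert#1\rVert}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\Mat}{\operatorname{Mat}}

\begin{document}

\title[Szemer\'edi's theorem, uniformly in the pattern]{Nearly Logarithmic Bounds for Szemer\'edi's Theorem, Uniformly in the Pattern}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $k\ge3$ we find $c_k>0$ such that, for large primes $p$, any subset of $\F_p$ of density at least
\[(\log p)^{-c_k/\log\log\log p}\]
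contains an affine copy of every $k$-element subset of $\F_p$. A bound of the same shape holds for all matrix patterns with invertible differences, in $\F_p^d$ and in $\Z^d$. In particular it holds for similar copies of any finite configuration in $\Z^2$. The proof is a density increment in a ring of generic matrices. It uses a Kelley--Meka type counting lemma for simplices and the inverse theorem of Leng, Sah and Sawhney.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Write $[N]=\{1,\dots,N\}$, and let $r_k(N)$ be the maximum size of a subset of $[N]$ free of $k$-term progressions. Szemer\'edi \cite{Sze} proved that $r_k(N)=o(N)$, and Gowers \cite{Gow01} that $r_k(N)\ll N(\log\log N)^{-c_k}$. Much stronger bounds were found by Kelley and Meka \cite{KM} for $k=3$ and by Green and Tao \cite{GT17} for $k=4$. For general $k$, Leng, Sah and Sawhney \cite{LSSa} obtained
\[r_k(N)\ll N\exp(-(\log\log N)^{c_k}),\]
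and a recent preprint of OpenAI \cite{OAI} gives $r_k(N)\ll N\exp(-(\log N)^{c_k})$.

These bounds apply to other patterns $x+a_1y,\dots,x+a_ky$ by placing the pattern inside a progression. The exponents then depend on the size of the $a_i$. But a typical $k$-element subset of $\F_p$ lies in no progression shorter than a power of $p$, and a noncollinear configuration in the plane lies in no progression at all.

Szemer\'edi's theorem is nevertheless true with constants depending only on the number of points. This follows from the removal lemma for linear systems \cite{KSV,Sha}, whose proof by hypergraph regularity gives Ackermann-type bounds. For three points, the corners theorem of Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} gives uniform quasipolynomial bounds. Prendiville \cite{Pre} obtained a saving of $(\log\log N)^{-c}$ for fixed four-point matrix patterns, and Grimmelt and Ter\"av\"ainen \cite{GrT} treat random coefficients. For $k\ge5$ we know of no published bound of fixed tower height which is uniform in the coefficients. We prove one that is nearly a power of the logarithm.

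\begin{theorem}\label{thm:main}
Fix $k\ge3$. There is $c_k>0$ such that the following holds for all primes $p$ large in terms of $k$. If $A\subseteq\F_p$ and
\[|A|\ge p\,(\log p)^{-c_k/\log\log\log p},\]
then for all distinct $a_1,\dots,a_k\in\F_p$ there are $x$ and $y\ne0$ with $x+a_1y,\dots,x+a_ky\in A$.
\end{theorem}

This follows from the case $d=1$ of a counting statement for matrix patterns. The matrices need not commute.

\begin{theorem}\label{thm:count}
Fix $k\ge3$ and $d\ge1$. Let $p$ be prime, let $A\subseteq\F_p^d$ have density $\delta>0$, and put $L=\log(10/\delta)$. If $M_1,\dots,M_k\in\Mat_d(\F_p)$ have invertible pairwise differences, then
\[\#\{(x,y)\colon x+M_1y,\dots,x+M_ky\in A\}\ge\exp(-L^{CL})\,p^{2d},\]
where $C$ depends only on $k$ and $d$.
\end{theorem}

There is also a version in the integers.

\begin{theorem}\label{thm:int}
Fix $k\ge3$ and $d\ge1$. There is $c>0$ such that the following holds for all large $n$. Let $M_1,\dots,M_k\in\Mat_d(\Z)$ have nonsingular pairwise differences and entries of size at most $n^{1/\log\log n}$. Then every subset of $[n]^d$ of density at least $(\log n)^{-c/\log\log\log n}$ contains $x+M_1y,\dots,x+M_ky$ for some $x\in\Z^d$ and nonzero $y\in\Z^d$.
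\end{theorem}

For example, let $d=2$ and let the $M_i$ be multiplications by Gaussian integers. Then this density forces a rotated and dilated copy of any given $k$-point subset of $\Z^2$.

These theorems strengthen the bound of \cite{LSSa} and make it uniform in the pattern, but they fall short of the quasipolynomial bounds one would hope for. They do not reach the threshold needed for a reciprocal-sum statement, and for a fixed progression the bound of \cite{OAI} is far stronger. Patterns with singular differences, such as axis-parallel squares, are not covered.

\subsection{Proof outline and techniques}

\subsubsection{A universal pattern}
The usual density increment passes to a subprogression, which may contain no copy of our pattern. We instead replace the coefficients by indeterminates $T_1,\dots,T_k$, and work in a box of polynomials with bounded degree and coefficients. The Cauchy--Schwarz argument controlling the $i$th point uses shifts by multiples of the differences $T_i-T_j$. All these families of shifts contain the multiples of $\Delta=\prod_{i<j}\det(T_i-T_j)$. We find the increment on a translate of $q\Delta$ times a smaller box, where $q$ is an integer, and on that set the pattern looks as it did before. Each step uses up a bounded amount of degree. With $O(L)$ steps, the boxes therefore have dimension $L^{O(1)}$.

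\subsubsection{Counting from upper bounds}
We need the density to grow by a constant factor at each step. In \cite{LSSa} this is arranged using $\exp(L^{O(1)})$ nilsequences at once, and that number determines the final bound. We use the grid norms of Kelley, Lovett and Meka \cite{KLM} instead. We show that if no face of a simplex has grid norm much above its mean, then there are at least half the expected number of simplices. For graphs, statements of this kind are due to \cite{KLM,FHHK} and rest on the spectral positivity argument of \cite{KM}. Our proof uses only H\"older's inequality and the fact that $\left(\begin{smallmatrix}1&1\\1&t\end{smallmatrix}\right)$ has trace norm greater than $2$ when $t<1$.

\subsubsection{Nonnegative tests and Schmidt's problem}
A large grid norm must then be converted into an increment on a single nilmanifold of dimension $L^{O(1)}$. The tool is a shift comparison theorem. This idea comes from \cite{OAI}, where it is combined with a counting argument for progressions. So does the plan of proving it by Kelley--Meka theory in degree one and Leng's equidistribution theory \cite{Len} in higher degree. We give a full proof of the version we need, and use no result of \cite{OAI}. Finally, a many-variable form of the Schmidt-type decomposition of \cite{LSSa} takes us back to a box. One step divides the logarithm of the side length by $L^{O(1)}$, which accounts for the quantity $L^{CL}$.

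\subsection{Organization and notation}
Implied constants may depend on $k$, $d$, a degree $s$, an order $r$ and a tolerance $\eps\in(0,1/2)$, all of which are fixed. The letter $C$ denotes a sufficiently large constant with the same dependencies, and may change between statements. The parameter $P\ge2$ measures complexity. A quantity is \emph{moderate} if it is at most $\exp(P^{O(1)})$. We write $e(t)=e^{2\pi it}$, and $|\cdot|$ is the supremum norm on vectors. A \emph{cube} of side $M$ and step $q\ge1$ is a set $x+q[M]^D\subseteq\Z^D$.

Section~\ref{sec:count} contains the counting lemma and Section~\ref{sec:shift} the shift comparison. In Section~\ref{sec:grid} we deduce an inverse theorem for grid norms. The main theorems are proved in Section~\ref{sec:proof}.

\section{Counting sparse simplices}\label{sec:count}
Let $X_1,\dots,X_r$ be finite probability spaces and let $F\ge0$ be a function on their product. For an integer $Q\ge1$, its \emph{grid norm} is defined by
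\[\snorm{F}_Q^{Q^r}=\E\prod_{\omega\in[Q]^r}F(x^\omega),\qquad x^\omega=(x_{1,\omega_1},\dots,x_{r,\omega_r}),\]
where the $x_{j,t}\in X_j$ are independent.

\begin{lemma}\label{lem:count}
For each $k\ge3$ there is $\eps_k>0$ with the following property. Let $Q$ be even, and let $F_1,\dots,F_k\ge0$ be functions on $X_1\times\dots\times X_k$, with $F_i$ independent of $x_i$. Suppose that for each $i$,
\[\E F_i\ge1-\eps_k,\qquad\snorm{F_i}_Q\le1+\eps_k,\qquad F_i\le(1+\eps_k)^Q,\]
where the grid norm is taken in the other $k-1$ variables. Then $\E F_1\cdots F_k\ge1/2$.
\end{lemma}

We use the standard inequality $\E\prod_\omega F_\omega(x^\omega)\le\prod_\omega\snorm{F_\omega}_Q$ for nonnegative functions $F_\omega$. To prove it, fix all variables except the $Q$ copies of $x_j$, so that the average factors, and apply H\"older's inequality; do this for each $j$ in turn. Taking some of the $F_\omega$ equal to $1$ gives
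\begin{equation}\label{eq:subgrid}
\E\prod_{\omega\in\Omega}F(x^\omega)\le\snorm{F}_Q^{|\Omega|}\qquad\text{for all }\Omega\subseteq[Q]^r.
\end{equation}
In particular $\E F\le\snorm{F}_Q$, and $\snorm{F}_Q$ is nondecreasing in $Q$.

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Write $\eps=\eps_k$. In this proof implied constants depend only on $k$.

\noindent\textbf{Step 1: Removing faces.}
Let $S\subseteq[k]$. Take $Q$ independent copies of $x_j$ for $j\in S$, and one copy of every other variable. These give points $x^\omega$ indexed by $\omega\in[Q]^S$. We claim that every real function $K$ satisfies
\begin{equation}\label{eq:remove}
\Big|\E K\prod_{j\in S}F_j\Big|\le(1+\eps)^{2k}\Big|\E\prod_{\omega\in[Q]^S}K(x^\omega)\Big|^{1/Q^{|S|}}.
\end{equation}
We treat the indices $j\in S$ one at a time. Suppose that $t$ variables have been replicated so far, and let $\Phi$ be the product of the $Q^t$ copies of $F_j$ now present. It does not depend on $x_j$. Since $Q$ is even, H\"older's inequality removes $\Phi$, replicates $x_j$ and takes a $Q$th root. By \eqref{eq:subgrid}, the cost is a factor
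\[\snorm{\Phi}_{L^{Q/(Q-1)}}\le(\E\Phi)^{1-1/Q}(\max\Phi)^{1/Q}\le(1+\eps)^{2Q^t}.\]
This factor enters the final bound with exponent $Q^{-t}$, which proves \eqref{eq:remove}.

\noindent\textbf{Step 2: Decoupling two faces.}
Let $a,b\notin S$ be distinct and let $0<\theta<1$. Take
\[K=\theta+\sqrt{1-\theta^2}\,(F_a+F_b)-\theta F_aF_b=\big\langle(1,F_a),U(1,F_b)\big\rangle,\qquad
U=\begin{pmatrix}\theta&\sqrt{1-\theta^2}\\\sqrt{1-\theta^2}&-\theta\end{pmatrix}.\]
Put $V_a=\E_{x_b}\bigotimes_\omega(1,F_a(x^\omega))$ and $V_b=\E_{x_a}\bigotimes_\omega(1,F_b(x^\omega))$. Because $F_a$ is independent of $x_a$ and $F_b$ is independent of $x_b$,
\[\E_{x_a,x_b}\prod_\omega K(x^\omega)=\big\langle V_a,U^{\otimes Q^{|S|}}V_b\big\rangle.\]
Let $F_a'$ denote $F_a$ evaluated with an independent copy of $x_b$. Expanding and using \eqref{eq:subgrid},
\[\E\langle V_a,V_a\rangle=\E\prod_\omega\big(1+F_a(x^\omega)F_a'(x^\omega)\big)\le\big(1+(1+\eps)^2\big)^{Q^{|S|}}.\]
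The same holds for $V_b$. As $U$ is orthogonal, Cauchy--Schwarz and \eqref{eq:remove} give
\begin{equation}\label{eq:trace}
\E K\prod_{j\in S}F_j\le2+O(\eps).
\end{equation}

\noindent\textbf{Step 3: Induction on the number of faces.}
Write $t(S)=\E\prod_{j\in S}F_j$. Suppose that $t(S)$, $t(S\cup\{a\})$ and $t(S\cup\{b\})$ are all at least $1-\eta$, where $\eps\le\eta<1$. With $\theta=\sqrt\eta$, inequality \eqref{eq:trace} yields
\[\theta(1-\eta)+2(1-\eta)^2-\theta\,t(S\cup\{a,b\})\le2+O(\eps).\]
Hence $t(S\cup\{a,b\})\ge1-O(\sqrt\eta)$. We have $t(S)\ge1-\eps$ when $|S|\le1$, so induction gives $t([k])\ge1-O(\eps^{2^{1-k}})$. This is at least $1/2$ if $\eps$ is small.
\end{proof}

\section{Shift comparison for nilsequences}\label{sec:shift}
It is convenient to describe nilmanifolds in exponential coordinates.

\begin{definition}\label{def:test}
A \emph{group of degree $s$ and complexity $P$} is a nilpotent Lie algebra $G=\R^{\dim G}$, with the Baker--Campbell--Hausdorff product, satisfying the following conditions.
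\begin{itemize}
\item $\dim G\le P$.
\item There are coordinate subspaces $G=G_1\supseteq\dots\supseteq G_{s+1}=\{0\}$ with $[G_i,G_j]\subseteq G_{i+j}$.
\item The product is given by polynomials with integer coefficients of size at most $e^P$.
\end{itemize}
Then $\Gamma_q=q\Z^{\dim G}$ is a lattice for every integer $q\ge1$. A \emph{polynomial sequence} is a map $g(n)=v_0+nv_1+\dots+n^sv_s$ with $v_0\in G$ and $v_i\in G_i$.

An \emph{$(s,P)$-nilsequence} is a function $F(g(n))$, where $|F|\le1$ and
\[F(u\lambda)=F(u),\qquad|F(vu)-F(u)|\le e^P|v|\qquad(u,v\in G,\ \lambda\in\Gamma_1).\]
It is an \emph{$(s,P)$-test} if $F$ takes values in $[0,1]$. Tests of degree $0$ are constants.

Let $f_1,f_2\colon\Z\to[0,1]$ be supported in a common interval of length $N$. We write $f_1\preceq_{s,P}f_2$ if $\sum_n(f_1-f_2)(n)\Psi(n)\le e^{-P}N$ for every $(s,P)$-test $\Psi$.
\end{definition}

The purpose of this section is to prove the following.

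\begin{prop}\label{prop:shift}
Let $s\ge0$ and $N\ge\exp(P^C)$, and suppose that $f_1\preceq_{s+1,P^C}f_2$. Let $J\colon\Z\to[0,1]$ be supported in an interval of length $N$. Then for all but at most $e^{-P}N$ integers $h$,
\[(1-\eps)f_1\,J(\cdot+h)\preceq_{s,P}f_2\,J(\cdot+h).\]
\end{prop}

\subsection{Preliminaries on nilsequences}
Definition~\ref{def:test} agrees with the definitions of \cite{LSSb} up to replacing $P$ by $P^{O(1)}$. In one direction, the suitably ordered coordinate vectors form a Mal'cev basis for $\Gamma_1$. In the other, one multiplies a Mal'cev basis by a moderate integer, which amounts to passing to a finite cover. Translates of $(s,P)$-tests are $(s,P)$-tests, and a product of at most $P$ of them is an $(s,P^{O(1)})$-test.

We use two standard facts; see the appendices of \cite{GT12,Len,LSSb}.
\begin{enumerate}
\item[(N1)] Let $q$ and $1/\eta$ be moderate. There is a partition of unity on $G/\Gamma_q$ into moderately many functions with moderate Lipschitz constants, such that any $u,u'\in G$ in the support of the same function satisfy $u'=vu\lambda$ with $|v|\le\eta$ and $\lambda\in\Gamma_q$. After rescaling coordinates, these functions give $(s,P^{O(1)})$-tests.
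\item[(N2)] Call a Lie subalgebra $H\subseteq G$ \emph{rational} if it is spanned by integer vectors of moderate size. Then every element of $H$ is a product $\kappa\mu$, with $\kappa\in H$ of moderate size and $\mu\in H\cap\Gamma_1$.
\end{enumerate}

We also need two deep results. The first is the inverse theorem \cite[Theorem~1.2]{LSSb}, which we state together with its easier converse \cite[Appendix~B]{LSSb}.

\begin{theorem}\label{thm:inverse}
Let $s\ge1$, let $N\ge\exp(P^C)$, and let $f\colon[N]\to\mathbb{C}$ be $1$-bounded. If $\snorm{f}_{U^{s+1}[N]}\ge e^{-P}$, then $|\E_{[N]}f\chi|\ge\exp(-P^{O(1)})$ for some $(s,P^{O(1)})$-nilsequence $\chi$. Conversely, if $|\E_{[N]}f\chi|\ge e^{-P}$ for an $(s,P)$-nilsequence $\chi$, then $\snorm{f}_{U^{s+1}[N]}\ge\exp(-P^{O(1)})$.
\end{theorem}

The second is Leng's equidistribution theorem \cite{Len}, in the form given in \cite[Corollary~5.5]{LSSb}.

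\begin{theorem}\label{thm:factor}
Let $F(g(n))$ be an $(s,P)$-nilsequence on $G$, and let $Z\subseteq G$ be a central coordinate subspace. Let $\xi$ be a nonzero linear form on $Z$ with integer coefficients of size at most $e^P$. Suppose that $F(\zeta u)=e(\xi(\zeta))F(u)$ for $\zeta\in Z$, that $N\ge\exp(P^C)$, and that $|\E_{n\in[N]}F(g(n))|\ge e^{-P}$. Then $g=\sigma g'\gamma$ for polynomial sequences such that:
\begin{itemize}
\item $|\sigma(n)|$ and $N|\sigma(n+1)-\sigma(n)|$ are moderate on $[N]$;
\item $g'$ takes values in a rational subalgebra $G'$ with $\xi(G'\cap Z)=0$;
\item the coefficients of $\gamma$ are rational, with a moderate common denominator.
\end{itemize}
\end{theorem}

\subsection{The linear case}
The case $s=0$ of Proposition~\ref{prop:shift} comes from the next lemma.

\begin{lemma}\label{lem:linear}
Let $N\ge\exp(P^C)$ be prime, let $f_1,f_2\colon\Z/N\Z\to[0,1]$, and put $\phi=(1-\eps)f_1-f_2$. Suppose that for some sets $X,Y$,
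\[S(X,Y):=\sum_{x\in X,\,y\in Y}\phi(x-y)\ge e^{-P}N^2.\]
Then some $N$-periodic $(1,P^{O(1)})$-test $\Psi$ has $\E(f_1-f_2)\Psi\ge\exp(-P^{O(1)})$.
\end{lemma}

A Bohr set of rank $R$ and radius $\rho$ is a set $B=\{x\colon\max_{j\le R}|1-e(\theta_jx/N)|\le\rho\}$. Its dilate $B_\lambda$ has radius $\lambda\rho$. It is \emph{regular} if $\big||B_{1+\lambda}|-|B|\big|\le100R|\lambda||B|$ whenever $|\lambda|\le1/(100R)$. Write $\mu_B$ for the uniform probability measure on $B$, and put $u\circ v(z)=\sum_xu(x)v(x-z)$.

We quote the core of the Kelley--Meka argument \cite{KM} as carried out on Bohr sets by Bloom and Sisask \cite{BS}. The statement combines their unbalancing step with their sifting and almost-periodicity step, and the latter uses \cite{SS}. We keep only the polynomial shape of the bounds.

\begin{prop}\label{prop:KM}
For each $\eps>0$ there are $\kappa_0,C_0>0$ such that the following holds for every even $t\ge C_0$. If $B$ is a regular Bohr set of rank $R\ge1$, define a \emph{child} of $B$ to be a regular Bohr set contained in $B_{e^{-2t}/R}$, of rank at most $R+t^{C_0}$ and size at least $\exp(-(Rt)^{C_0})|B|$.

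Every such $B$ has children $B',B''$ with the following property. Put $\sigma=\mu_{B'}*\mu_{B''}$ and $\nu=\sigma*\sigma$. For every $A\subseteq B$ of density $\alpha\ge e^{-t}$, either
\[\snorm{(1_A-\alpha1_B)\circ(1_A-\alpha1_B)}_{L^t(\nu)}\le\eps\alpha^2|B|,\]
or $A$ has density at least $(1+\kappa_0)\alpha$ on a translate of a child of $B$.
\end{prop}

We will split $X\times Y$ into pieces to which the first alternative applies. Decompositions of this kind appear in \cite{AFKLM,JLLOS}.

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
Use Proposition~\ref{prop:KM} with $\eps/6$ in place of $\eps$. Fix a constant $\kappa\le10^{-6}$ with $1+\kappa<(1+\kappa_0)(1-\sqrt\kappa)$. Let $t=O(P)$ be even and at least a large constant times $P$, and put $\tau=2^{-t/2}$. Regard the whole group as a Bohr set of rank one. Its descendants within $O(P^3)$ generations have rank $P^{O(1)}$ and density $\exp(-P^{O(1)})$, and we use no other Bohr sets.

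Suppose first that $f_1-f_2$ has mean greater than $\tau^2$ on a translate of such a set $B$. If $B$ is the whole group, take $\Psi=1$. Otherwise $B$ has radius $\rho\ge\exp(-P^{O(1)})$, since $N$ is a large prime. Put $\lambda=\tau^2/(1000R)$ and
\[\Psi(x)=\max\Big(0,\,1-\max_j|1-e(\theta_jx/N)|/(\lambda\rho)\Big).\]
This is a test supported on $B_\lambda$, with mean at least $\exp(-P^{O(1)})$. By regularity, convolving $\mu_B$ with $\Psi/\sum\Psi$ changes it by at most $\tau^2/2$ in $\ell^1$. So some translate of $\Psi$ has the required property.

We may therefore assume that
\begin{equation}\label{eq:bohr}
\E_{x+B}(f_1-f_2)\le\tau^2\qquad\text{for all $x$ and all such $B$},
\end{equation}
and seek a contradiction. Let $\Lambda(B)\in[0,1]$ be the least nonnegative number such that
\[S(X,Y)\le\Lambda(B)\,|B|\sqrt{|X||Y|}\]
whenever each of $X$ and $Y$ lies in a translate of $B$. We will show that
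\begin{equation}\label{eq:recur}
\Lambda(B)\le\tfrac12\Lambda^*+O(\sqrt\tau),
\end{equation}
where $\Lambda^*$ is the maximum of $\Lambda$ over the descendants of $B$ within $O(P^2)$ generations. Iterating $t$ times gives $\Lambda(\Z/N\Z)=O(\sqrt\tau)<e^{-P}$, contrary to hypothesis.

\noindent\textbf{Step 1: Splitting into flat pieces.}
Consider a subset of a translate of a Bohr set, of density $\beta$. Call it \emph{$\ell$-flat} if its density is at most $(1+\kappa)\beta$ on all translates of all descendants within $\ell$ generations.

Let $Y$ lie in a translate of $B$, with $|Y|>\tau|B|$, and let $B^\flat$ be a descendant of $B$. Since $|B+B^\flat|\le2|B|$, the set $Y$ has density at least $|Y|/(2|B|)$ on some translate of $B^\flat$. Restrict $Y$ to that translate. As long as the result is not $\ell$-flat, restrict it further to a translate which shows this. After at most $I=O(P)$ restrictions we reach an $\ell$-flat piece.

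Remove this piece from $Y$ and repeat, until at most $\tau|B|$ points remain. We obtain disjoint pieces $Y_j$, of densities $\beta_j\ge\tau/2$ in translates of Bohr sets $B_j$ which are at most $I\ell$ generations below $B^\flat$. If $n_j$ points remain just before $Y_j$ is removed, then $\beta_j\ge n_j/(2|B|)$. Hence
\begin{equation}\label{eq:split}
\sum_j|B_j|\sqrt{\beta_j}=\sum_j\frac{|Y_j|}{\sqrt{\beta_j}}\le\sqrt{2|B|}\sum_j\frac{n_j-n_{j+1}}{\sqrt{n_j}}\le3\sqrt{|B||Y|}.
\end{equation}

Now let $X$ and $Y$ lie in translates of $B$. Split $X$ in this way with $\ell=2I+2$, taking $B^\flat$ to be any child of $B$. For each resulting piece $X'$, with Bohr set $B_X$, split $Y$ with $\ell=2$ and $B^\flat=B_X$.

\noindent\textbf{Step 2: A pair of flat pieces.}
Let $X',Y'$ be such a pair of pieces, of densities $\alpha,\beta$ in translates of $B_X,B_Y$. Let $W$ be a child of $B_Y$. The flatness of both pieces applies to $W$ and to its children. Let $W',W'',\sigma,\nu$ be given by Proposition~\ref{prop:KM} for $W$.

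Put $X_a=(X'-a)\cap W$ and $Y_b=(Y'-b)\cap W$, with densities $\alpha_a,\beta_b$ in $W$. Define
\[\Sigma(a,b)=\frac1{|W|}\sum_{x\in X_a,\,y\in Y_b}\nu(x-y)\,\phi(a-b+x-y).\]
Then $\sum_{a,b}\Sigma(a,b)=c\,S(X',Y')$, where $c=|W|^{-1}\sum_{x,y\in W}\nu(x-y)\in[1/2,1]$.

Call $a$ \emph{good} if $\alpha_a\ge(1-\sqrt\kappa)\alpha$, and \emph{bad} if $0<\alpha_a<(1-\sqrt\kappa)\alpha$. At most $(1+\kappa)|B_X|$ of the $\alpha_a$ are nonzero. Each is at most $(1+\kappa)\alpha$, and their sum is $\alpha|B_X|$. So at most $3\sqrt\kappa|B_X|$ values of $a$ are bad. The same definitions and estimates apply to $b$.

Suppose that $a$ and $b$ are good. By flatness, the first alternative of Proposition~\ref{prop:KM} holds for $X_a$ and for $Y_b$. Put $u=1_{X_a}-\alpha_a1_W$ and $v=1_{Y_b}-\beta_b1_W$. Since
\[\snorm{u\circ v}_{L^t(\nu)}^t=\big\langle\E_{z\sim\sigma}u(\cdot+z)^{\otimes t},\ \E_{z\sim\sigma}v(\cdot+z)^{\otimes t}\big\rangle,\]
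Cauchy--Schwarz gives $\snorm{u\circ v}_{L^t(\nu)}\le(\eps/6)\alpha_a\beta_b|W|$. On the support of $\nu$, regularity gives
\[1_{X_a}\circ1_{Y_b}=\alpha_a\beta_b|W|+u\circ v+O(\tau^3|W|).\]
By Markov's inequality, $1_{X_a}\circ1_{Y_b}$ therefore lies between $(1\pm\eps/2)\alpha_a\beta_b|W|$ outside a set of $\nu$-measure at most $2^{-t}=\tau^2$. As $(1-\eps)(1+\eps/2)\le1-\eps/2$, we conclude from \eqref{eq:bohr} that
\[\Sigma(a,b)\le(1-\eps/2)\alpha_a\beta_b\,\E_{z\sim\nu}(f_1-f_2)(a-b+z)+2\tau^2\le3\tau^2.\]

For the other pairs, write
\[\nu(x-y)=|W''|^{-2}\sum_{z,z'}(\mu_{W'}*\mu_{W'})(z-z')\,1_{z+W''}(x)\,1_{z'+W''}(y).\]
Apply the definition of $\Lambda(W'')$ to each term, and then Cauchy--Schwarz. This gives
\[\Sigma(a,b)\le\Lambda^*\sqrt{\alpha_a\beta_b}\le2\Lambda^*\sqrt{\alpha\beta}.\]
There are at most $12\sqrt\kappa|B_X||B_Y|$ such pairs with $\alpha_a\beta_b\ne0$. Since $\sqrt{\alpha\beta}\ge\tau/2$, we obtain
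\[S(X',Y')\le\big(48\sqrt\kappa\,\Lambda^*+O(\tau)\big)\sqrt{\alpha\beta}\,|B_X||B_Y|.\]

\noindent\textbf{Step 3: Summing over the pieces.}
Use \eqref{eq:split} twice, and bound the contribution of the leftover points trivially. Then
\[S(X,Y)\le\big(432\sqrt\kappa\,\Lambda^*+O(\tau)\big)|B|\sqrt{|X||Y|}+2\tau|B|^2.\]
If $|X||Y|\ge\tau|B|^2$, the last term is at most $2\sqrt\tau|B|\sqrt{|X||Y|}$. Otherwise we simply have $S(X,Y)\le|X||Y|\le\sqrt\tau|B|\sqrt{|X||Y|}$. This proves \eqref{eq:recur}.
\end{proof}

\subsection{Lowering the degree}
We first show that a biased central coordinate is determined by the other coordinates, once we pass to a finite cover.

\begin{lemma}\label{lem:rigid}
Under the hypotheses of Theorem~\ref{thm:factor}, there are moderate integers $q,K\ge1$ with the following property. Let $m\ge1$ be an integer and let $0<\eta<1/K$. Suppose that $n,n'\in[N]$ satisfy $n\equiv n'\pmod{mq}$ and $|n-n'|\le\eta N$, and that
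\[g(n')=\zeta\,v\,g(n)\,\lambda\qquad\text{with }\zeta\in Z,\quad|v|\le\eta,\quad\lambda\in\Gamma_{mq}.\]
Then $\xi(\zeta)$ is within $K\eta$ of $m\Z$.
\end{lemma}

\begin{proof}
Take the factorization $g=\sigma g'\gamma$, and let $H=G'+Z$. This is a rational subalgebra. Extend $\xi$ to a linear form on $H$ which vanishes on $G'$. Since $Z$ is central, the extension vanishes on $[H,H]$, so it is a group homomorphism. It has moderate norm, and there is a moderate integer $q_1$ such that $q_1\xi$ is integer-valued on $H\cap\Gamma_1$.

The hypothesis can be rewritten as
\begin{equation}\label{eq:rigid}
g'(n')=\zeta\,v'\,g'(n)\,\lambda',\qquad v'=\sigma(n')^{-1}v\,\sigma(n),\qquad\lambda'=\gamma(n)\,\lambda\,\gamma(n')^{-1}.
\end{equation}
Here $|v'|/\eta$ is moderate. The coordinates of $\lambda'$ are polynomials in $n$, $n'-n$ and $\lambda$, with a moderate common denominator $q_2$. They vanish when $n'=n$ and $\lambda=0$. So the choice $q=q_1q_2$ gives $\lambda'\in\Gamma_{mq_1}$.

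By (N2), write $g'(n)=\kappa\mu$ and $\zeta^{-1}g'(n')=\kappa'\mu'$ in $H$. Then
\[\mu\lambda'\mu'^{-1}=\kappa^{-1}v'^{-1}\kappa'.\]
This is an integer point whose distance from $\kappa^{-1}\kappa'\in H$ is at most a moderate multiple of $\eta$. The subspace $H$ is cut out by integer equations with moderate coefficients. So if $K$ is large, this integer point lies in $H$. It follows that $\lambda',v'\in H$. Applying $\xi$ to \eqref{eq:rigid} gives $\xi(\zeta)=-\xi(v')-\xi(\lambda')$, and $\xi(\lambda')\in m\Z$.
\end{proof}

Next we replace arbitrary functions by nilsequences which do not depend on the shift. The proof is the dual function argument that Manners \cite{Man} calls stashing.

\begin{lemma}\label{lem:stash}
Let $s\ge1$ and $N\ge\exp(P^C)$, and let $H\subseteq[-N,N]$ have size at least $e^{-P}N$. Let $u,v$ be $1$-bounded. Suppose that for each $h\in H$ some $(s,P)$-nilsequence $\chi_h$ satisfies
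\[|\E_{n\in[N]}u(n)v(n+h)\chi_h(n)|\ge e^{-P}.\]
Then there are $(s+1,P^{O(1)})$-nilsequences $a,b$ such that
\[|\E_{n\in[N]}a(n)b(n+h)\chi_h(n)|\ge\exp(-P^{O(1)})\]
for at least $\exp(-P^{O(1)})N$ elements $h\in H$.
\end{lemma}

\begin{proof}
For functions $u'$ on $[N]$ and $v'$ on $(-N,2N]$, put
\[\mc{A}(u',v')=\E_{h\in H}\E_{n\in[N]}\,c_h\,u'(n)v'(n+h)\chi_h(n).\]
Choose the phases $c_h$ so that $\mc{A}(u,v)\ge e^{-P}$.

Suppose that $u',v'$ are $1$-bounded and $|\mc{A}(u',v')|\ge\exp(-P^{O(1)})$. The converse part of Theorem~\ref{thm:inverse} gives
\[\sum_h\snorm{u'\,v'(\cdot+h)}_{U^{s+1}[N]}^{2^{s+1}}\ge\exp(-P^{O(1)})N.\]
Up to normalization, the sum is a Gowers inner product of order $s+2$, with $u'$ on one face of the cube and $\overline{v'}$ on the opposite face. By the Gowers--Cauchy--Schwarz inequality, both $u'$ and $v'$ have $U^{s+2}$-norm at least $\exp(-P^{O(1)})$ on their intervals.

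Write $\mc{A}(u',v)=\E_{[N]}u'\mc{D}$, where $\mc{D}$ is $1$-bounded. Then $\mc{A}(\overline{\mc{D}},v)=\E|\mc{D}|^2\ge e^{-2P}$, so $\mc{D}$ has large $U^{s+2}$-norm. Theorem~\ref{thm:inverse} gives a nilsequence $a$ with $|\mc{A}(a,v)|\ge\exp(-P^{O(1)})$. The same argument in the second variable replaces $v$ by a nilsequence $b$. Averaging over $h$ finishes the proof.
\end{proof}

The next lemma lowers the degree of a family of tests while keeping them nonnegative.

\begin{lemma}\label{lem:lower}
Let $s\ge1$ and $N\ge\exp(P^C)$. Let $\phi\colon[N]\to[-1,1]$ and $J\colon\Z\to[0,1]$. Suppose that for at least $e^{-P}N$ integers $h\in[-N,N]$ there is an $(s,P)$-test $\Psi_h$ with
\[\E_{n\in[N]}\phi(n)J(n+h)\Psi_h(n)\ge e^{-P}.\]
Then there are $(s+1,P^{O(1)})$-tests $a,b$ such that the same hypothesis holds for $\phi a$ and $Jb$, with $s-1$ in place of $s$ and $P^{O(1)}$ in place of $P$.
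\end{lemma}

\begin{proof}
Let $H$ be the set of these $h$. For a given $h$, call $\E_{n\in[N]}\phi(n)J(n+h)\psi(n)$ the \emph{score} of a function $\psi$. Write $\Psi_h=F_h(g_h(n))$ on a group $G^h$, and let $Z^h=G^h_s$, which is central.

\noindent\textbf{Step 1: Discarding frequencies.}
Convolve $F_h$ along the torus $Z^h/(Z^h\cap\Gamma_1)$ with a Fej\'er kernel of moderate order. This preserves the range $[0,1]$ and changes $F_h$ by at most $e^{-P}/8$. We may then write $F_h=\sum_\xi F_{h,\xi}$. The sum is over at most $K_0$ integer frequencies of moderate size, where $K_0$ is moderate. Each $F_{h,\xi}$ defines an $(s,P)$-nilsequence and satisfies $F_{h,\xi}(\zeta u)=e(\xi(\zeta))F_{h,\xi}(u)$ for $\zeta\in Z^h$.

Call $\xi$ \emph{significant} if the score of $F_{h,\xi}(g_h(n))$ has modulus at least $e^{-P}/(8K_0)$. Let $V_h$ be the real span of the significant frequencies, and put $\widetilde F_h=\sum_{\xi\in V_h}F_{h,\xi}$. This is the average of $F_h$ over the subtorus annihilated by $V_h$, so it takes values in $[0,1]$. The score of $\widetilde F_h(g_h(n))$ is at least $\frac34e^{-P}$. Choose a basis $\xi_{h,1},\xi_{h,2},\dots$ of $V_h$ consisting of significant frequencies. It has at most $P$ elements.

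\noindent\textbf{Step 2: Finding fixed nilsequences.}
Fix $i\le P$, and consider those $h$ for which $\xi_{h,i}$ is defined. Apply Lemma~\ref{lem:stash} with $\chi_h=F_{h,\xi_{h,i}}(g_h(n))$, and remove the $h$ that satisfy its conclusion. Repeat until fewer than $e^{-P}N/(2P)$ values remain. Every application uses the same parameters, so we get a list of moderately many pairs of nilsequences.

Do this for every $i$, and pigeonhole on the choice of one pair from each list. We obtain a set $H'\subseteq H$ of size at least $\exp(-P^{O(1)})N$, and $(s+1,P^{O(1)})$-nilsequences $a_i,b_i$ independent of $h$, such that
\begin{equation}\label{eq:bias}
\big|\E_{n\in[N]}a_i(n)\,b_i(n+h)\,F_{h,\xi_{h,i}}(g_h(n))\big|\ge\exp(-P^{O(1)})
\end{equation}
whenever $h\in H'$ and $\xi_{h,i}$ is defined.

Let $G^a$ be the product of the groups underlying the $a_i$, together with a copy of $\R^2$ carrying the sequence $(n,n/N)$. Let $g^a$ be the product sequence. Define $G^b$ and $g^b$ in the same way from the $b_i$, without the extra factor.

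\noindent\textbf{Step 3: Eliminating the top layer.}
For $h\in H'$, consider the sequence $(g_h(n),g^a(n),g^b(n+h))$ and the central subspace $Z^h$. By \eqref{eq:bias}, Lemma~\ref{lem:rigid} applies to each $\xi_{h,i}$, and gives a moderate integer $q_{h,i}$. By Cramer's rule there is a moderate integer $m_h$ such that every frequency of $\widetilde F_h$ has the form $m_h^{-1}\sum_ic_i\xi_{h,i}$, with integers $c_i$ of moderate size. After pigeonholing, we may assume that $q=2m_h\prod_iq_{h,i}$ does not depend on $h$.

Let $1/\eta$ be a sufficiently large moderate number. Apply (N1) with these $q$ and $\eta$ to $G^a$, $G^b$ and $G^h/Z^h$. This writes the constant $1$ as a sum of moderately many products
\begin{equation}\label{eq:product}
a(n)\,b(n+h)\,\Psi'(n).
\end{equation}
Here $\Psi'$ is an $(s-1,P^{O(1)})$-test, and $a,b$ are $(s+1,P^{O(1)})$-tests from lists that do not depend on $h$.

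Suppose that $n,n'\in[N]$ lie in the support of one such product. The factor $\R^2$ forces $n\equiv n'\pmod q$ and $|n-n'|\le\eta N$. Also $g_h(n')=\zeta vg_h(n)\lambda$ with $\zeta\in Z^h$, $|v|\le\eta$ and $\lambda\in\Gamma_q$. The same holds in $G^a$ and $G^b$ with no factor $\zeta$. By Lemma~\ref{lem:rigid}, each $\xi_{h,i}(\zeta)$ is within a moderate multiple of $\eta$ of $m_h\Z$. Hence $|e(\xi(\zeta))-1|/\eta$ is moderate for every frequency $\xi$ of $\widetilde F_h$. By the choice of $\eta$,
\[|\widetilde F_h(g_h(n'))-\widetilde F_h(g_h(n))|\le e^{-P}/4.\]

So, up to an error of $e^{-P}/4$ on $[N]$, the function $\widetilde F_h(g_h(n))$ is a combination of the products \eqref{eq:product} with coefficients in $[0,1]$. One of these products must have score at least $\exp(-P^{O(1)})$. A last use of the pigeonhole principle makes $a$ and $b$ independent of $h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shift}]
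After translating, we may assume that $f_1$, $f_2$ and $J$ are supported in $[N]$. If the conclusion fails, then the hypothesis of Lemma~\ref{lem:lower} holds for $\phi=(1-\eps)f_1-f_2$. Apply that lemma $s$ times, so that the tests become constants. We obtain $(s+1,P^{O(1)})$-tests $a,b$ and a set $Y\subseteq[-N,N]$ with
\[\sum_{h\in Y}\sum_x(\phi a)(x-h)\,(Jb)(x)\ge\exp(-P^{O(1)})N^2.\]
The function $Jb$ is an average of the indicators of its level sets, so we may replace it by $1_X$ for some $X\subseteq[N]$. Reduce modulo a prime between $10N$ and $20N$, and apply Lemma~\ref{lem:linear} to $f_1a$ and $f_2a$. This gives a $(1,P^{O(1)})$-test $\Psi$ with $\sum(f_1-f_2)a\Psi\ge\exp(-P^{O(1)})N$. For large $C$ this contradicts $f_1\preceq_{s+1,P^C}f_2$.
\end{proof}

\section{An inverse theorem for grid norms}\label{sec:grid}
For $f\colon\Z^D\to[0,1]$, let $\snorm{f}_{r,Q,N}$ be the grid norm $\snorm{\cdot}_Q$ of the function $f(z_1+\dots+z_r)$, where each $z_j$ is uniform on $[N]^D$.

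\begin{theorem}\label{thm:grid}
Let $r\ge2$, $D,Q\le P$, $\alpha\ge e^{-P}$ and $N\ge\exp(P^C)$. Suppose that $f\colon\Z^D\to[0,1]$ has $\snorm{f}_{r,Q,N}\ge(1+\eps)\alpha$. Then $f$ has mean at least $\alpha$ on a cube of side at least $N^{1/P^C}$ contained in $[0,rN]^D$.
\end{theorem}

We first work in one dimension, with tests in place of cubes.

\begin{lemma}\label{lem:grid-test}
Let $r\ge1$, $Q\le P$, $e^{-P}\le\alpha\le1$ and $N\ge\exp(P^C)$. Let $f\colon\Z\to[0,1]$ be supported in an interval $I$ of length $N$. If $f\preceq_{r-1,P^C}\alpha1_I$, then $\snorm{f}_{r,Q,N}\le(1+\eps)\alpha$.
\end{lemma}

\begin{proof}
For $r=1$, use the constant test. Now assume the lemma for $r$, and consider $r+1$. Write $f_c(n)=\prod_{j\le Q}f(n+c_j)$, so that
\[\snorm{f}_{r+1,Q,N}^{Q^{r+1}}=\E_{c\in[N]^Q}\snorm{f_c}_{r,Q,N}^{Q^r}.\]
Let $\eps'=\eps/4$, and let $P_1$ be a large constant power of $P$. Put $J_j(n)=\prod_{i\le j}(1-\eps')f(n+c_i)$.

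Fix $j\ge2$ and $c_1,\dots,c_{j-1}$. By Proposition~\ref{prop:shift}, for all but a proportion $e^{-P_1}$ of the choices of $c_j$, every $(r-1,P_1)$-test $\Psi$ satisfies
\[\sum J_j\Psi\le\alpha\sum J_{j-1}\Psi+e^{-P_1}N.\]
For $j=1$ this holds by hypothesis, with $J_0=1_{I-c_1}$. So outside a proportion $Qe^{-P_1}$ of the tuples $c$,
\[(1-\eps')^Qf_c\preceq_{r-1,P_1/2}\alpha^Q1_{I-c_1}.\]
For these $c$ we apply the case $r$, with $P^2$ in place of $P$. It gives $\snorm{f_c}_{r,Q,N}\le(1+\eps')(\alpha/(1-\eps'))^Q$. The remaining $c$ contribute at most $Qe^{-P_1}\le(\eps'\alpha)^{Q^{r+1}}$ to the average. Therefore
\[\snorm{f}_{r+1,Q,N}\le\frac{1+\eps'}{1-\eps'}\,\alpha+\eps'\alpha\le(1+\eps)\alpha.\qedhere\]
\end{proof}

To pass from a test to a cube we use Schmidt's theorem \cite{Sch}, with the explicit dependence recorded in \cite[Proposition~2.2]{LSSa}. For real numbers $\theta_1,\dots,\theta_R$ and fixed $j\ge1$, it states that
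\begin{equation}\label{eq:schmidt}
\min_{1\le q\le N}\max_{i\le R}\snorm{q^j\theta_i}_{\R/\Z}\ll_jRN^{-c_j/R^2}.
\end{equation}
The next lemma extends \cite[Lemma~2.1]{LSSa} to many variables. It uses the same induction along the filtration, which is attributed there to Green and Tao.

\begin{lemma}\label{lem:schmidt}
Let $G$ and $F$ be as in Definition~\ref{def:test}, and let $D\le P$ and $N\ge\exp(P^C)$. Let $g\colon\Z^D\to G$ have polynomial coordinates of degree $O(1)$. Then for some $c\ge P^{-O(1)}$, all but a proportion $N^{-c}$ of $[N]^D$ can be partitioned into cubes of side at least $N^c$, on each of which $F(g(z))$ varies by at most $N^{-c}$.
\end{lemma}

\begin{proof}
First consider at most $P$ real polynomials of degree at most $j=O(1)$. We claim that there is such a partition with the following property. In the parameter $t$ of each cube $x+qt$, every polynomial is the sum of an integer polynomial, a constant in $[0,1)$, and a polynomial bounded by $N^{-c}$ on the cube, all of degree at most $j$.

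The claim is trivial for $j=0$. For $j\ge1$, apply \eqref{eq:schmidt} to the at most $P^{j+1}$ coefficients $\theta$ of degree $j$. We find $q\le N^{1/2}$ such that every $\snorm{q^j\theta}_{\R/\Z}\le N^{-c_1}$, where $P^{-O(1)}\le c_1\le1$. Tile $[N]^D$ by cubes of step $q$ and side $M=\lfloor N^{c_1/(4j)}\rfloor$. The uncovered proportion is at most $DqM/N$. On each cube, the part of degree $j$ in $t$ is an integer polynomial plus a polynomial of size at most $P^jM^jN^{-c_1}\le N^{-c_1/2}$. Now apply the case $j-1$ on $[M]^D$ to the terms of lower degree. This proves the claim.

Suppose that $g$ takes values in $G_i$. Applying the claim to its coordinates, we write $g=\sigma_i+\gamma_i$ on each cube. Both terms take values in $G_i$, the term $\gamma_i$ is integral, and $\sigma_i$ is within $N^{-c}$ of a constant of size at most $1$. Modulo $G_{i+1}$, the group law on $G_i$ is addition. So $\sigma_i^{-1}g\gamma_i^{-1}$ takes values in $G_{i+1}$, and its coordinates are polynomials of degree $O(1)$.

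Do this for $i=1,\dots,s$, subdividing the cubes each time. On each final cube, $g=\sigma_1\cdots\sigma_s\gamma_s\cdots\gamma_1$, and so $F(g)=F(\sigma_1\cdots\sigma_s)$. Only $O(1)$ subdivisions were made, so we still have $c\ge P^{-O(1)}$. The variation of $F(g)$ on a cube is at most a moderate multiple of $N^{-c}$, and we absorb this factor by decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Grid norms are nondecreasing in $Q$. After multiplying $P$ by a constant, we may therefore assume that $Q/D$ is at least a large constant. Put $N_0=rN+1$ and $\widetilde N=N_0^D$. The linear map $\iota(z)=\sum_iz_iN_0^{i-1}$ is a bijection from the integer points of $[0,rN]^D$ to those of $I=[0,\widetilde N)$. Let $\widetilde f=f\circ\iota^{-1}$ on $I$, and let $\widetilde f=0$ elsewhere.

The set $\iota([N]^D)$ has density at least $(r+1)^{-D}$ in $[\widetilde N]$. Restricting all $rQ$ variables to this set gives
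\[\snorm{\widetilde f}_{r,Q,\widetilde N}\ge(r+1)^{-DrQ/Q^r}\snorm{f}_{r,Q,N}>(1+\eps/2)\alpha.\]
By Lemma~\ref{lem:grid-test}, some $(r-1,P^{O(1)})$-test $\Psi$ satisfies
\[\E_{z\in[0,rN]^D}(f(z)-\alpha)\Psi(\iota(z))\ge\exp(-P^{O(1)}).\]
Apply Lemma~\ref{lem:schmidt} to $\Psi\circ\iota$. Discard the uncovered points, and replace $\Psi\circ\iota$ by a nonnegative constant on each cube. The average changes by at most $2N^{-c}$, so it stays positive. Hence $f-\alpha$ has positive mean on one of the cubes.
\end{proof}

\section{Completing the proof}\label{sec:proof}

\subsection{The ring of generic matrices}
Let $T_1,\dots,T_k$ be $d\times d$ matrices whose $kd^2$ entries are distinct indeterminates. Let $\mc{R}$ be the ring of all $d\times d$ matrices of integer polynomials in these indeterminates. Put
\[\Delta=\prod_{i<j}\det(T_i-T_j),\qquad S_{ij}=\Delta\,(T_i-T_j)^{-1}\quad(i\ne j).\]
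The polynomial $\Delta$ is central in $\mc{R}$ and has degree $w=d\binom k2$. Each $S_{ij}$ lies in $\mc{R}$ and has degree $w-1$.

Listing coefficients identifies the elements of $\mc{R}$ of degree at most $m$ with $\Z^{D(m)}$, where $D(m)=d^2\binom{m+kd^2}{kd^2}$. Let $\mc{B}(m,N)\subseteq\mc{R}$ correspond to $[N]^{D(m)}$.

Fix a field $\mathbb{K}$ and matrices $M_1,\dots,M_k\in\Mat_d(\mathbb{K})$ with invertible pairwise differences. Substituting their entries for the indeterminates gives a ring homomorphism $\pi\colon\mc{R}\to\Mat_d(\mathbb{K})$, with $\pi(T_i)=M_i$. The matrices $\pi(\Delta)$ and $\pi(S_{ij})$ are invertible. We call $A\subseteq\mc{R}$ \emph{free} if there are no $x,y\in\mc{R}$ such that $\pi(y)$ is invertible and $x+T_iy\in A$ for all $i$. None of the constants below depends on $\mathbb{K}$ or on the $M_i$.

\subsection{The density increment}

\begin{lemma}\label{lem:increment}
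There is $c=c(k,d)>0$ with the following property. Let $w\le m\le P$, and suppose that $\mathbb{K}$ has characteristic zero or greater than $N$. Let $A\subseteq\mc{B}(m,N)$ have density $\delta\ge e^{-P}$. Then at least one of the following holds:
\begin{itemize}
\item $N\le\exp(P^C)$;
\item $A$ is not free;
\item for some $N'$ with $N^{1/P^C}\le N'\le N$, there is a free subset of $\mc{B}(m-w,N')$ of density at least $(1+c)\delta$.
\end{itemize}
\end{lemma}

We first deduce the main theorems.

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:count} and \ref{thm:int} given Lemma~\ref{lem:increment}]
Let $L=\log(10/\delta)$. Starting from density $\delta/2$, the third alternative can occur only $O(L)$ times in succession. With $P=O(L)$, each occurrence lowers $m$ by $w$ and divides $\log N$ by at most $L^{O(1)}$. So there are integers
\[m=O(L),\qquad N\le\exp(L^{O(L)}),\]
depending only on $k,d,\delta$, with the following property. If $\mathbb{K}$ has characteristic zero or greater than $N$, then no subset of $\mc{B}=\mc{B}(m,N)$ of density at least $\delta/2$ is free. For vectors $u,v$, put
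\[A_{u,v}=\{x\in\mc{B}\colon u+\pi(x)v\in A\}.\]

For Theorem~\ref{thm:count}, take $\mathbb{K}=\F_p$. If $p\le N$, the $\delta p^d$ solutions with $y=0$ suffice. Suppose that $p>N$. The mean density of $A_{u,v}$ over $u,v\in\F_p^d$ is $\delta$, so $A_{u,v}$ is not free for at least $\delta p^{2d}/2$ pairs $(u,v)$. A witness $(x,y)$ is determined by the two points $x+T_1y$ and $x+T_2y$ of $\mc{B}$. Hence one witness serves at least $\delta p^{2d}/(2|\mc{B}|^2)$ pairs. For this witness the map
\[(u,v)\mapsto(u+\pi(x)v,\ \pi(y)v)\]
is injective, and it sends each of those pairs to a solution. Since $|\mc{B}|=N^{D(m)}\le\exp(L^{O(L)})$, Theorem~\ref{thm:count} follows.

Theorem~\ref{thm:main} follows too. Under its hypothesis we have $\exp(L^{CL})<p$ if $c_k$ is small, while at most $p$ solutions have $y=0$.

For Theorem~\ref{thm:int}, take $\mathbb{K}=\mathbb{Q}$ and $v=(1,0,\dots,0)$. If $c$ is small, then $N\le\exp(\sqrt{\log n})$ and $m=o(\log\log n)$. So every $x\in\mc{B}$ has
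\[|\pi(x)v|\le D(m)\,N\,n^{m/\log\log n}\le n^{1/2}.\]
The mean density of $A_{u,v}$ over $u\in[n]^d$ is therefore at least $\delta-O(n^{-1/2})\ge\delta/2$. Thus some $A_{u,v}$ is not free. A witness $(x,y)$ gives the required pattern, with base point $u+\pi(x)v$ and difference $\pi(y)v\ne0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:increment}]
Assume that $N>\exp(P^C)$ and that $A$ is free. Put $\eps=\eps_k/(2k)$ and $N_1=\lfloor\sqrt N\rfloor$. Choose an even $Q=O(P)$ with $(1+\eps)^Q\ge1/\delta$. For $x\in\mc{R}$, define $f_x(z)=1_A(x+\Delta z)$ on the elements $z$ of degree at most $m-w$. We regard $f_x$ as a function on $\Z^{D(m-w)}$.

\noindent\textbf{Step 1: Some grid norm is large.}
Suppose for contradiction that
\begin{equation}\label{eq:flat}
\snorm{f_x}_{k-1,Q,N_1}\le(1+\eps)\delta\qquad\text{for all }x\in\mc{R}.
\end{equation}
For $i\ne j$, let the $z_{ij}$ be independent and uniform in $\mc{B}(m-w,N_1)$. Let $X_j$ be the probability space of the tuple $(z_{ij})_{i\ne j}$. For $x_0\in\mc{B}(m,N)$, put
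\[y_j=\sum_{i\ne j}S_{ij}z_{ij},\qquad F_i=\delta^{-1}1_A\Big(x_0+\sum_j(T_i-T_j)y_j\Big).\]
Then $F_i$ does not depend on the coordinate in $X_i$.

Fix $i$. For $j\ne i$ we have $(T_i-T_j)y_j=\Delta z_{ij}+u_j$, where $u_j$ is independent of $z_{ij}$. In the average defining $\snorm{F_i}_Q$, the $Q$ copies of $X_j$ contribute the $Q$th power of a nonnegative average. By Jensen's inequality, this does not decrease if all $Q$ copies are made to share the same $u_j$. Doing this for each $j\ne i$ and using \eqref{eq:flat}, we get
\[\E F_i\le\snorm{F_i}_Q\le\delta^{-1}\sup_x\snorm{f_x}_{k-1,Q,N_1}\le1+\eps.\]

The element $\sum_j(T_i-T_j)y_j$ has degree at most $m$ and coefficients $O(N_1)$. So the average of $\E F_i$ over $x_0$ is at least $1-O(D(m)N_1/(\delta N))\ge1-\eps$. Choose $x_0$ with $\sum_i\E F_i\ge k(1-\eps)$. Then $\E F_i\ge1-2k\eps$ for every $i$.

By Lemma~\ref{lem:count}, all the $F_i$ are nonzero with probability at least $\delta^k/2$. On this event, $x+T_iy\in A$ for all $i$, where
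\[x=x_0-\sum_jT_jy_j,\qquad y=\sum_jy_j.\]
Now condition on everything except the constant term $Y\in[N_1]^{d\times d}$ of $z_{12}$. Then $\pi(y)=\pi(S_{12})(Y+Y_0)$ for a fixed matrix $Y_0$. The set $[N_1]$ embeds in $\mathbb{K}$, so by the Schwartz--Zippel lemma $\pi(y)$ is singular with probability at most $d/N_1<\delta^k/2$. This contradicts the assumption that $A$ is free.

\noindent\textbf{Step 2: Passing to a smaller box.}
So \eqref{eq:flat} fails for some $x$. Apply Theorem~\ref{thm:grid} to $f_x$, with $r=k-1$, $\alpha=(1+\eps/3)\delta$, tolerance $\eps/3$, and $P^{O(1)}$ in place of $P$. We obtain a cube $x'+q\mc{B}(m-w,N')$ on which $f_x$ has mean at least $(1+\eps/3)\delta$. Here $N'\ge N^{1/P^{O(1)}}$, and $q,N'\le kN_1\le N$. The set
\[A'=\{z\in\mc{B}(m-w,N')\colon x+\Delta x'+q\Delta z\in A\}\]
therefore has density at least $(1+\eps/3)\delta$.

Since $q\Delta$ is central, a pattern in $A'$ with difference $y$ gives a pattern in $A$ with difference $q\Delta y$. Also $\pi(q\Delta)$ is invertible, because $1\le q\le N$. So $A'$ is free.
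\end{proof}

\end{document}
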